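\documentclass[a4paper,12pt]{amsart}
\usepackage[left=3cm,right=3cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Char}{char}
\DeclareMathOperator{\loc}{loc}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
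\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bh}{\mathbf{h}}

\begin{document}

\title[The main conjecture for the adjoint of a weight one form]{On the main conjecture for the adjoint of a weight one modular form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the cyclotomic main conjecture for the adjoint representation of a tetrahedral, octahedral or icosahedral newform of weight one, at every regular prime outside an explicit finite set: the $p$-adic $L$-function of Hida and Schmidt generates the characteristic ideal of the Selmer group of Greenberg and Vatsal. The proof uses a Beilinson--Flach Euler system that exists only in weight one. Its Galois representation is reducible and has finite image, but its local condition at $p$ ties the two summands together, and we show that this suffices for a Kolyvagin argument.
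\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a cuspidal newform $g=\sum a_nq^n$ of weight one, level $N$ and character $\eta$, and a prime $p\nmid N$. Roset, Rotger and Vatsal \cite{RRV} showed that the analytic $\cL$-invariant of the adjoint representation $\ad^0(g)$ agrees, up to an algebraic factor, with the one defined by Greenberg \cite{Gr}. They pointed out that this is what one expects from the main conjecture for $\ad^0(g)$, and that the latter was open. The aim of this article is to prove that main conjecture for exotic forms.

The main conjecture for symmetric squares goes back to Coates and Schmidt \cite{CS}. The natural tool for it is the Euler system of Beilinson--Flach elements \cite{LLZ}, \cite{KLZ}, but this belongs to the reducible representation $1\oplus\ad^0$, and the trivial summand puts an unwanted factor in the norm relations. Loeffler and Zerbes \cite{LZ} got around this by twisting with a Dirichlet character, and obtained one divisibility for the twist when the Galois image is large. Another Euler system for the adjoint was constructed by Urban \cite{Ur}. In weight one the image is finite and there are no critical values. The algebraic side of the theory is then due to Greenberg and Vatsal \cite{GV}, and Maksoud \cite{Ma1} proved a divisibility for the two-dimensional representation attached to $g$. The recent work of Zhang \cite{Zh} on Stark units over complex cubic fields bears on the adjoint of certain octahedral forms, but we know of no comparison between those units and the $p$-adic $L$-function considered here.

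To state the results, embed $\bar\Q$ in $\mathbb C$ and in $\bar\Q_p$. Let $E$ be a large enough finite extension of $\Q_p$, with integers $\cO$ and residue field $\F$. Let $V$ be a stable $\cO$-lattice in the Artin representation $\varrho_g$, and write
\[
U=\End(V)=\cO\oplus W,
\]
where $W$ consists of the endomorphisms of trace zero. A bar denotes reduction to $\F$. Let $H$ be the field cut out by $W$ and put $\Delta=\Gal(H/\Q)$. Denote by $\alpha,\beta$ the eigenvalues of the arithmetic Frobenius $\Fr_p$ on $V$. We make the following hypotheses throughout:
\begin{enumerate}
\item[(A1)] $g$ is exotic, that is, $\Delta$ is $A_4$, $S_4$ or $A_5$;
\item[(A2)] $g$ is regular at $p$, that is, $\alpha\neq\beta$;
\item[(A3)] $p\nmid \#\varrho_g(G_\Q)$, and $H^0(\Q_\ell,\bar U(1))=0$ for every prime $\ell\mid N$.
\end{enumerate}
They force $p\geq5$. The last condition holds as soon as $p\nmid \ell^{60}-1$ for all $\ell\mid N$, so (A3) excludes finitely many primes.

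Let $\Q_\infty=\bigcup\Q_n$ be the cyclotomic $\Z_p$-extension, $\Gamma$ its Galois group and $\gamma$ the generator corresponding to $1+p$. Put $\Lambda=\cO[[\Gamma]]$ and $t=\gamma-1$. For $F\in\Lambda[1/p]$ we write $F[s]$ for its value at $\gamma\mapsto(1+p)^s$. The symbol $\sim$ means equality up to a unit of $\Lambda$ or of $\cO$.

We first describe the analytic side. Let $g_\alpha$ be the $p$-stabilization with $U_p$-eigenvalue $\alpha$, and let $g^*=\sum\bar a_nq^n$. The $p$-adic $L$-function of Hida and Schmidt is given by Dasgupta's factorization \cite{Da}
\[
L_p(g_\alpha,g^*,s)=\zeta_p(s)\,L_p(\ad^0(g_\alpha),s),\qquad s\in\Z_p,
\]
which we take as its definition. The left-hand side is Hida's Rankin $L$-function, normalized as in \S\ref{SectionAn}, on the branch through $s=1$. Its denominator is the congruence number $c_\alpha\in\cO$ of Definition \ref{defc}, so there is $\theta_\alpha\in\Lambda$ with
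\[
\theta_\alpha[1-s]=c_\alpha\, L_p(\ad^0(g_\alpha),s).
\]

On the algebraic side, the eigenlines $V_\alpha,V_\beta$ of $\Fr_p$ give a decomposition
\[
W=W_1\oplus W_{\alpha/\beta}\oplus W_{\beta/\alpha},\qquad W_{\alpha/\beta}=\Hom(V_\beta,V_\alpha),\quad W_{\beta/\alpha}=\Hom(V_\alpha,V_\beta).
\]
Put $D=W\otimes E/\cO$ and $D^+=W_{\beta/\alpha}\otimes E/\cO$. Let $\cX_\alpha$ be the Pontryagin dual of the Selmer group
\[
\ker\Big(H^1(\Q_\infty,D)\to H^1(I_p,D/D^+)\times\prod_{v\nmid p}H^1(I_v,D)\Big)
\]
of \cite{GV}, where the inertia groups are those of $\Q_\infty$.

\begin{theorem}\label{main}
Under {\rm (A1-2-3)}, the $\Lambda$-module $\cX_\alpha$ is torsion and
\[
\Char_\Lambda(\cX_\alpha)=(\theta_\alpha).
\]
\end{theorem}

The equality includes the $\mu$-invariants, and holds for either choice of $\alpha$. We also obtain a statement about the class groups of the non-abelian fields $H\Q_n$. Let
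\[
\cU=\varprojlim_n\big(W\otimes\cO_{H\Q_n}[1/p]^\times\big)^\Delta,\qquad
\cY=\varprojlim_n\big(W\otimes\mathrm{Cl}(\cO_{H\Q_n}[1/p])\big)^\Delta .
\]
The $W$-component of the Beilinson--Flach element of the pair $(g_\alpha,g^*_{1/\alpha})$ is an element $\kappa_W\in\cU$. Let $\cE_N\in\Lambda$ be the product of Euler factors at the primes dividing $N$ given by Proposition \ref{FE}.

\begin{theorem}\label{main2}
Under {\rm (A1-2-3)}, the module $\cU$ is free of rank one, $\kappa_W$ is divisible by $\cE_N$, and
\[
\Char_\Lambda(\cY)=\Char_\Lambda\big(\cU/\Lambda\,\cE_N^{-1}\kappa_W\big).
\]
\end{theorem}

Thus $\cE_N^{-1}\kappa_W$ plays for $\ad^0(g)$ the role that cyclotomic units play for an even Dirichlet character. We do not prove that it comes from Stark units. Nor do we treat dihedral forms, or the branches of the $p$-adic $L$-function other than the one containing the trivial zero.

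The proof runs as follows. Since $\varrho_g$ is split at $p$, the forms $g$ and $g^*$ can be stabilized independently, as was exploited in \cite{DR} and \cite{RR}. The pair $(g_\alpha,g^*_{1/\beta})$ is the one that deforms to adjoints of higher weight, and its local condition at $p$ respects the decomposition $U=\cO\oplus W$. The pair $(g_\alpha,g^*_{1/\alpha})$ has no such deformation, and its local condition couples the two summands. In \S\ref{SectionKol}, which contains the main new argument, we use this coupling to prove that its Euler system gives the expected bound. The resulting quotient of the analytic by the algebraic $L$-function is the same element of $\Lambda$ for $\alpha$ and for $\beta$. To show that it is a unit we evaluate it at the trivial character, comparing Hida's formula for the $\cL$-invariant with the easy inequality in Wiles' numerical criterion \cite{Wi}. This requires one of the two $\cL$-invariants to be non-zero, which follows from Roy's strong six exponentials theorem. The $p$-adic Schanuel conjecture, a proof of which has been announced by OpenAI (see \cite{Bl}), would give the non-vanishing of both; we do not use it.

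\section{The $p$-adic $L$-function}\label{SectionAn}

We recall Hida's construction and establish the two properties of it that we need: a functional equation and a formula for the value at $s=1$. Both are known in substance (\cite{Hi}, \cite{Da}, \cite{RR}). We give proofs because we must control all constants up to $p$-adic units.

\subsection{The Hida family through $g_\alpha$}

Let $\T$ be the local factor determined by $g_\alpha$ of the ordinary cuspidal Hecke algebra of tame level $N$. It is finite and flat over $\cO[[T]]$, where weight $k$ corresponds to $1+T=(1+p)^{k-1}$. By our hypotheses $\bar\varrho_g$ is absolutely irreducible, $p$-distinguished and of conductor $N$. Hence $\T$ is reduced, all its classical points are new at $N$, and there is a deformation $\varrho_\T:G_\Q\to\mathrm{GL}_2(\T)$. In a suitable basis $\varrho_\T|_{G_{\Q_p}}$ is upper triangular, and its lower right entry is the unramified character sending $\Fr_p$ to $U_p$.

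\begin{lemma}\label{inertia}
For $\ell\mid N$, reduction maps $\varrho_\T(I_\ell)$ isomorphically onto $\bar\varrho_g(I_\ell)$. The algebra $\T$ is topologically generated by $U_p$ and the traces of $\varrho_\T$.
\end{lemma}
\begin{proof}
The group $I_\ell\cap\ker\bar\varrho_g$ acts through its maximal pro-$p$ quotient $\Z_p(1)$. If it acted non-trivially, then the first layer of the $\mathfrak m_\T$-adic filtration on which it did so would give a non-zero element of $H^0(\Q_\ell,\bar U(-1))$. But $\bar U(-1)$ is semisimple and dual to $\bar U(1)$, so this group vanishes by (A3). The operator $U_\ell$ is then the average of the traces of the finitely many images of lifts of $\Fr_\ell$, as one checks at classical points. The remaining generators other than $U_p$ are traces or determinants.
\end{proof}

Let $\mathfrak P$ be the kernel of the map $\T\to\cO$ given by $g_\alpha$, and let $\Omega=\mathfrak P/\mathfrak P^2$. By Bella\"iche--Dimitrov \cite[Theorem 1.1]{BD}, $\T$ is \'etale over $\cO[[T]]$ at $\mathfrak P$. So $\Omega$ has rank one and $dT$ is not torsion. Define $a'_\alpha\in E$ and $\delta_\alpha\in\cO\smallsetminus\{0\}$ by
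\[
dU_p=a'_\alpha\,dT\ \text{ in }\Omega\otimes E,\qquad \Fitt_\cO(\Omega/\cO\,dT)=(\delta_\alpha).
\]
Comparing the images of $dT$ and $dU_p$ in $\Omega$ modulo torsion, we get
\begin{equation}\label{fitt}
\Fitt_\cO(\Omega/\cO\,dU_p)=(\delta_\alpha a'_\alpha).
\end{equation}

Let $\ba$ be the unique branch through $g_\alpha$, let $\I$ be its normalized coefficient ring, and let $\nu:\I\to\cO$ be the point $g_\alpha$. Taking the coefficient of $\ba$ defines a linear form $\lambda_\ba$ on ordinary $\I$-adic cusp forms. Its image is a fractional ideal $I_\ba\supset\I$.

\begin{lemma}\label{cong}
We have $I_\ba\subset\I_{\ker\nu}$ and $\delta_\alpha\,\nu(I_\ba)\subset\cO$.
\end{lemma}
\begin{proof}
Let $\mathfrak J$ be the kernel of $\pi:\T\otimes_{\cO[[T]]}\I\to\I$. If an operator $h$ annihilates $\mathfrak J$, then $hF=a_1(hF)\,\ba$ for every $\I$-adic form $F$, so $\pi(h)I_\ba\subset\I$. This applies to all $h\in\Fitt(\mathfrak J)$. Since $\mathfrak J/\mathfrak J^2=\Omega_{\T/\cO[[T]]}\otimes_\T\I$, we have $\nu\pi(\Fitt(\mathfrak J))=(\delta_\alpha)$.
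\end{proof}

\begin{definition}\label{defc}
The congruence number of $g_\alpha$ is the element $c_\alpha\in\cO$, unique up to a unit, with $\nu(I_\ba)=c_\alpha^{-1}\cO$. By Lemma \ref{cong}, $c_\alpha$ divides $\delta_\alpha$.
\end{definition}

Let $\ba^*$ be the new branch attached to $\ba\otimes\eta^{-1}$; it passes through $g^*_{1/\beta}$. By Lemma \ref{inertia} twisting identifies the two local Hecke algebras, so $I_{\ba^*}=I_\ba$.

\subsection{Hida's measure}

Let $\bh$ be another Hida family of tame level $N$. Hida's $p$-adic Rankin $L$-function $\cD(\ba,\bh,s)$ has coefficients in $I_\ba$, and its last variable runs over the characters of $\Z_p^\times$. We only use weights $k\equiv l\equiv1\pmod{p-1}$ with trivial wild character. If $f$ and $h$ are the corresponding newforms of level $N$ and $l\le s\le k-1$, then
\begin{equation}\label{interp}
\cD(f,h,s)=\frac{e_p(f,h,s)}{(1-\frac{\beta_f}{\alpha_f})(1-\frac{\beta_f}{p\alpha_f})}\cdot
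\frac{\Gamma(s)\Gamma(s-l+1)\,L^{\mathrm{imp}}(f,h,s)}{\pi^{2s-l+1}(-i)^{k-l}2^{2s+k-l}\langle f,f\rangle_{\Gamma_1(N)}}
\end{equation}
by \cite[Theorems 2.7.4 and 7.7.2]{KLZ}. Here $\alpha_f,\alpha_h$ are the unit roots,
\[
e_p(f,h,s)=\Big(1-\frac{p^{s-1}}{\alpha_f\alpha_h}\Big)\Big(1-\frac{p^{s-1}}{\alpha_f\beta_h}\Big)\Big(1-\frac{\beta_f\alpha_h}{p^s}\Big)\Big(1-\frac{\beta_f\beta_h}{p^s}\Big),
\]
and $L^{\mathrm{imp}}$ is the Rankin $L$-function with the factor $(1-a_\ell(f)a_\ell(h)\ell^{-s})^{-1}$ at each $\ell\mid N$. By its construction \cite[\S5]{LLZ}, $\cD(\ba,\bh,s)$ is a unit multiple of
\begin{equation}\label{qexp}
\lambda_{\ba^*}\big(e_{\mathrm{ord}}(\bh\cdot\mathbf E)\big),\qquad
\mathbf E=\sum_{p\nmid uv}u^{s-l}v^{k-1-s}(\zeta^u+\zeta^{-u})q^{uv},
\end{equation}
where $\zeta$ is a primitive $N$th root of unity and $u,v\geq1$.

As $U_p$ kills $g^*(q^p)\,\mathbf E$, the specialization $\cD(g_\alpha,g^*,s)$ does not depend on the stabilization of $g^*$. Define $\cF_\alpha,\cF^*_\alpha,\cG_\alpha\in c_\alpha^{-1}\Lambda$ by requiring that, for integers $s\equiv0\pmod{p-1}$,
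\[
\cF_\alpha[s]=\cD(g_\alpha,g^*,s),\qquad \cF_\alpha^*[s]=\cD(g^*_{1/\beta},g,s),\qquad \cG_\alpha[s]=\cD(g_\alpha,g^*,1-s).
\]
The function $L_p(g_\alpha,g^*,s)$ of the introduction is $\cG_\alpha[1-s]$. On this branch $\zeta_p$ is a unit divided by $t$, so
\begin{equation}\label{theta}
\theta_\alpha\sim t\,c_\alpha\,\cG_\alpha .
\end{equation}

\begin{proposition}\label{FE}
There is a non-zero $\cE_N\in\Lambda$, independent of the choice of $\alpha$, such that
\[
\cF_\alpha\sim\cF_\alpha^*\sim\cE_N\,\cG_\alpha .
\]
Every irreducible factor of $\cE_N$ divides $\gamma^{p^n}-1$ for some $n$.
\end{proposition}
\begin{proof}
Let $f$ and $h$ be specializations of $\ba$ and $\ba^*$. Write
\[
L^{\mathrm{imp}}(f,h,s)=C(f,h,s)\,L(f\otimes h,s).
\]
By Lemma \ref{inertia}, the conductor $M$ of $f\otimes h$ is constant. By the same lemma, $C$ is a product over $\ell\mid N$ of characteristic polynomials of $\Fr_\ell$ on free modules over the family, evaluated at $\ell^{-s}$. So $C$ interpolates in all three variables. For $k=l=1$ it is a product of factors $1-\xi\ell^{-s}$, with $\xi$ an eigenvalue of $\Fr_\ell$ on $U^{I_\ell}$. On the branch $s\equiv1$ these are units, by (A3). On the branch $s\equiv0$ they are units if $\xi\ne1$, and divide some $\gamma^{p^n}-1$ if $\xi=1$. Let $\cE_N$ be their product on the latter branch.

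The representations $f\otimes h$ and $f^*\otimes h^*$ are isomorphic. Hence the complex functional equation relates $L(f\otimes h,s)$ to itself at $s'=k+l-1-s$, with sign $\pm1$. One also has $e_p(f,h,s')=e_p(f^*,h^*,s')=e_p(f,h,s)$. Thus \eqref{interp} gives
\[
\big(\cD(f,h,s)\,C(f,h,s')\big)^2=M^{s'-s}\big(\cD(f,h,s')\,C(f,h,s)\big)^2
\]
at all critical points with $s\equiv0\pmod{p-1}$. These are Zariski dense, and $M^{s'-s}$ interpolates to a unit. Specializing at $k=l=1$ we get $\cF_\alpha^2\sim(\cE_N\cG_\alpha)^2$, and $\Lambda$ is factorial. The same argument applies to $\cF_\alpha^*$, because replacing $(f,h)$ by $(f^*,h^*)$ in \eqref{interp} changes only $C$, and does not change $C$ in weight one.
\end{proof}

\begin{proposition}\label{value}
We have $\cG_\alpha[0]\sim a'_\alpha$.
\end{proposition}
\begin{proof}
This is Hida's argument. In \eqref{qexp} take $l=s=1$ and $h=g^*_{1/\beta}$, and let $k$ vary. The series
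\[
F_\zeta=(1-p^{k-2})\,\zeta_\Q(2-k)+\sum_{p\nmid v}v^{k-2}(\zeta^u+\zeta^{-u})q^{uv}
\]
is an Eisenstein series of weight $k-1$, and $\mathbf E=F_\zeta(q)-F_{\zeta^p}(q^p)$. We have $U_p(h\cdot F_{\zeta^p}(q^p))=(U_ph)\,F_{\zeta^p}$. Moreover $F_{\zeta^p}$ is the transform of $F_\zeta$ by a tame diamond operator, and $h$ and $\ba^*$ have the same tame character. Therefore \eqref{qexp} equals
\[
\frac{1-\alpha/a_p(\ba)}{T}\cdot\lambda_{\ba^*}\big(e_{\mathrm{ord}}(h\cdot TF_\zeta)\big).
\]
At $\nu$ the first factor takes the value $a'_\alpha/\alpha$. The series $TF_\zeta$ is a $\cO[[T]]$-adic form whose value at $T=0$ is the constant $-(1-p^{-1})\log_p(1+p)$, a unit. Since $h$ is the specialization of $\ba^*$ at $\nu$, the second factor takes this same value.
\end{proof}

\section{Greenberg's Selmer group}\label{SectionAlg}

In this section we express the characteristic ideals of $\cX_\alpha$ and $\cX_\beta$ in terms of a single cohomology class $z$, and study them at the trivial character. For Selmer complexes and their duality we refer to \cite{Ne}.

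\subsection{A Selmer complex for $\End(V)$}

Let $e:U\to\End(V_\alpha)=\cO$ be the projection, and put $U^+=\ker e$. Note that $e$ is surjective both on the scalars and on $W_1$.

\begin{definition}
Let $Q$ be a finite set of primes not dividing $Np$. Let $A$ be a complete local noetherian $\cO$-algebra with residue field $\F$, equipped with a residually trivial character $\chi:G_\Q\to A^\times$ unramified outside $Q\cup\{p\}$. We denote by $C_Q(A)$ the Selmer complex of $U(1)\otimes A(\chi)$ with the local condition given by $U^+$ at $p$, no condition at $Q$, and the unramified condition elsewhere. We write $C=C_\emptyset$. For $A=\Lambda$ the character $\chi$ is the inverse of the tautological one.
\end{definition}

Inertia at $\ell\mid N$ acts through a group of order prime to $p$, so these complexes are perfect and commute with base change. The complex $C_Q(\F)$ has no $H^0$. It has no $H^3$ either: the dual of that group consists of scalars lying in $(\bar U^+)^\perp=\End(\bar V_\alpha)$. The Euler characteristic formulas give $h^1-h^2=2-1=1$. Hence $C_Q(A)$ is represented by a complex
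\[
A^{s+1}\xrightarrow{\ \Phi\ }A^s
\]
in degrees $1$ and $2$, and one may take $s=\dim H^2(C_Q(\F))$. The vector of signed maximal minors of $\Phi$ is an element of $H^1(C_Q(A))$. Up to a unit it does not depend on the representative, since any representative is the sum of the minimal one and a contractible one. (It is a basic element in the sense of \cite{BS}.) Let
\[
z\in H^1(C(\Lambda))
\]
be this element for $Q=\emptyset$ and $A=\Lambda$.

As $\alpha/\beta$ is residually non-trivial, the cohomology of $G_{\Q_p}$ with values in $W_{\alpha/\beta}(1)\otimes\Lambda(\chi)$ is free of rank one and lies in degree one. Projecting to $W_{\alpha/\beta}$ and choosing a basis gives a map
\[
\loc_\alpha:H^1(C(\Lambda))\to\Lambda .
\]
Projecting to $W_{\beta/\alpha}$ gives $\loc_\beta$ in the same way. Put $f_\alpha=\loc_\alpha(z)$ and $f_\beta=\loc_\beta(z)$. Let $C^\alpha$ and $C^\beta$ be the complexes obtained from $C$ on replacing $U^+$ by the kernels of these projections, namely $\Hom(V,V_\beta)$ and $\Hom(V/V_\alpha,V)$. They are represented by $\Phi$ with one row added, so their determinants are $f_\alpha$ and $f_\beta$.

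\subsection{Computation of the characteristic ideals}

\begin{proposition}\label{char}
The projection $U\to W$ induces an isomorphism $H^1(C(\Lambda))\simeq\cU$. If $f_\alpha\neq0$, then $\cU$ is free of rank one, $\cX_\alpha$ and $\cY$ are torsion, and
\[
\Char(\cY)=\Char(\cU/\Lambda z),\qquad \Char(\cX_\alpha)=(tf_\alpha).
\]
The same holds for $\beta$.
\end{proposition}
\begin{proof}
The submodule $U^+$ maps isomorphically onto $W$. So there is a triangle
\begin{equation}\label{triangle}
C'\to C(\Lambda)\to C'',
\end{equation}
where $C'$ is the Selmer complex of $\Lambda(\chi)(1)$ with the zero condition at $p$, and $C''$ is that of $W(1)\otimes\Lambda(\chi)$ with no condition at $p$. The complex $C'$ is dual to the cohomology of $E/\cO$ over the ring of $p$-integers of $\Q_\infty$. This lies in degree zero, by weak Leopoldt and because $\Q_\infty$ is the maximal pro-$p$ extension of $\Q$ unramified outside $p$. Thus $C'=(\Lambda/t)[-3]$. By Kummer theory $H^1(C'')=\cU$, which gives the first assertion. From \eqref{triangle} and from Poitou--Tate duality, respectively, we obtain exact sequences
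\[
0\to H^2(C(\Lambda))\to H^2(C'')\to\Lambda/t\to0,\qquad 0\to\cY\to H^2(C'')\to\Lambda/t\to0 .
\]
In the second, $\Lambda/t$ is the local $H^2$ at $p$, and $\cY$ appears as the dual of the group of everywhere locally trivial classes in $H^1(\Q_\infty,D)$.

Suppose $f_\alpha\ne0$. Then $z\neq0$, so $H^2(C(\Lambda))$ is torsion. Its characteristic ideal is generated by the greatest common divisor of the coordinates of $z$, and dividing $z$ by this gives a basis of $\ker\Phi$. This proves the formula for $\cY$.

The local condition at $p$ defining $\cX_\alpha$ is the sum of $H^1(\Q_{\infty,p},D^+)$ and of the unramified classes with values in $W_1\otimes E/\cO$. Its dual is $\Lambda\oplus\Lambda/t$, and Poitou--Tate duality gives
\[
0\to\cU\to\Lambda\oplus\Lambda/t\to\cX_\alpha\to\cY\to0,
\]
where the first component of the first map is $\loc_\alpha$. Hence $\Char(\cX_\alpha)$ equals $t\cdot\loc_\alpha(\cU)\cdot\Char(\cU/\Lambda z)=(tf_\alpha)$.
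\end{proof}

\subsection{The value at the trivial character}

\begin{proposition}\label{easy}
We have $f_\alpha[0]\in\delta_\alpha a'_\alpha\cO$ and $f_\beta[0]\in\delta_\beta a'_\beta\cO$.
\end{proposition}
\begin{proof}
The element $f_\alpha[0]$ generates the Fitting ideal of $H^2(C^\alpha(\cO))$. The dual of this module surjects onto the group of classes in $H^1(\Q,U\otimes E/\cO)$ that are unramified outside $p$ and come at $p$ from $\Hom(V,V_\beta)^\perp=\Hom(V/V_\beta,V)$. The equivariant involution $u\mapsto u-\mathrm{tr}(u)$ of $U$ takes this last module to $\Hom(V,V_\beta)$, so we may use that condition instead.

Let $\partial:\T\to E/\cO$ be an $\cO$-derivation at $\mathfrak P$ with $\partial U_p=0$. Consider the cocycle $\partial\varrho_\T\cdot\varrho_g^{-1}$. Its class is unramified outside $p$ by Lemma \ref{inertia}. On $G_{\Q_p}$ its bottom row vanishes, so it takes values in $\Hom(V,V_\beta)\otimes E/\cO$. If it is a coboundary, then $\partial$ kills all traces and so $\partial=0$. Thus $\Omega/\cO\,dU_p$ is a subquotient of $H^2(C^\alpha(\cO))$, and we conclude by \eqref{fitt}.

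For $\beta$ the orthogonal complement is already $\Hom(V,V_\alpha)$, and one uses the family through $g_\beta$.
\end{proof}

\subsection{Non-vanishing}

We use two transcendence results. By Brumer's theorem \cite{Br}, the kernel of $\log_p:\bar\Q\otimes\bar\Q^\times\to\bar\Q_p$ is the line spanned by $p$. Roy's strong six exponentials theorem \cite{Ro} concerns $2\times3$ matrices whose entries are $\bar\Q$-linear combinations of $p$-adic logarithms of algebraic numbers. It says that if the rows are linearly independent over $\bar\Q$, and so are the columns, then the matrix has rank two. Applications of this kind to $p$-adic regulators appear in \cite{Ma2}.

\begin{proposition}\label{nonzero}
Neither $f_\alpha$ nor $f_\beta$ vanishes at a non-trivial finite order character of $\Gamma$. At least one of $f_\alpha[0]$, $f_\beta[0]$ is non-zero.
\end{proposition}
\begin{proof}
Suppose that $f_\alpha$ vanishes at a character $\psi$ of $\Gal(\Q_n/\Q)$. Then the specialization of $C^\alpha$ at $\psi$, with coefficients in $\bar\Q_p$, has a non-zero class in degree one. The specialization of $C'$ has no $H^1$, so the $W$-component $w$ of this class is non-zero. It lies in $Z\otimes_{\bar\Q}\bar\Q_p$, where
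\[
Z=\big(W_{\bar\Q}(\psi^{-1})\otimes\cO_{H\Q_n}[1/p]^\times\big)^{G_\Q}
\]
and $W_{\bar\Q}$ is a model of $W$ over $\bar\Q$. Choose a basis of $W_{\bar\Q}$ adapted to the three lines $W_1,W_{\alpha/\beta},W_{\beta/\alpha}$. Each element of $Z$ then has three coordinates in $\bar\Q\otimes\cO_{H\Q_n}[1/p]^\times$. As $W$ is irreducible, the coordinates of a basis of $Z$, together with $p$, are linearly independent. By Brumer's theorem the logarithms of these coordinates are linearly independent over $\bar\Q$.

If $\psi\neq1$, then $\dim Z=1$ by Dirichlet's theorem. So the $W_{\alpha/\beta}$-coordinate of $w$ has non-zero logarithm, contrary to the local condition. The same applies to $\beta$.

If $\psi=1$, then $\dim Z=2$, and the six logarithms form a matrix of rank two by Roy's theorem. The scalar component of our class is a multiple of the Kummer class of $p$. Since $e$ kills the class at $p$, the $W_1$-coordinate of $w$ has logarithm zero, and this determines $w$ up to a scalar. If $f_\alpha[0]=f_\beta[0]=0$, then the other two logarithms of $w$ vanish as well, and the matrix has rank at most one. This is a contradiction.
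\end{proof}

\section{Beilinson--Flach elements}\label{SectionBF}

We collect what is needed from the work of Kings, Lei, Loeffler and Zerbes. Let $\Delta_q$ be the maximal $p$-quotient of $(\Z/q)^\times$ and put $\Delta_Q=\prod_{q\in Q}\Delta_q$. We equip $\Lambda[\Delta_Q]$ with the inverse $\chi$ of the tautological character. Fix an integer $c>1$ prime to $6Np$ with $c^2\not\equiv1\pmod p$.

\begin{theorem}[\cite{LLZ}, \cite{KLZ}]\label{BF}
For each finite set $Q$ of primes not dividing $6cNp$ there is a class $\kappa_Q\in H^1(C_Q(\Lambda[\Delta_Q]))$. Writing $\kappa=\kappa_\emptyset$, these classes have the following properties.
\begin{enumerate}
\item The image of $\kappa_Q$ in $H^1(C_Q(\Lambda))$ is $\prod_{q\in Q}\mathcal P_q\cdot\kappa$, where $\mathcal P_q\in\Lambda$ is congruent modulo $q-1$ to a unit times $\det(1-\chi(\Fr_q)\Fr_q\mid U\otimes\Lambda)$.
\item We have $\loc_\alpha(\kappa)\sim c_\alpha\cF_\alpha$ and $\loc_\beta(\kappa)\sim c_\beta\cF^*_\beta$.
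\end{enumerate}
\end{theorem}
\begin{proof}
We explain the translation. Take the classes ${}_c\mathcal{BF}_m$ of \cite[\S8.1]{KLZ}, with $m=\prod_{q\in Q}q$, for the Hida families through $g_\alpha$ and $g^*_{1/\alpha}$. These families are non-Eisenstein and $p$-distinguished, so their Galois modules and ordinary filtrations are free. In weight one they specialize to $V$ and $V^*$, with unramified quotients $V_\alpha$ and $V_\alpha^*$. Specialize the classes there, project to the branch of the twists $U(1-s)$ with $s\equiv0\pmod{p-1}$, corestrict to the field with group $\Delta_Q$, and apply Shapiro's lemma. This defines $\kappa_Q$.

The quotient denoted $\mathcal F^{--}$ in \cite{KLZ} becomes $e:U\to\End(V_\alpha)$, and the image of the class in its local cohomology is zero by \cite[Proposition 8.1.7]{KLZ}. At $\ell\mid N$ all classes in cyclotomic Iwasawa cohomology are unramified. Since $H^0(\Q_p,\F(1))=0$, the class belongs to $H^1(C_Q(\Lambda[\Delta_Q]))$. Property (1) is the norm relation of \cite[Theorem 3.4.1]{LLZ} and \cite[\S11.4]{KLZ}. Conventions on inverses do not matter, because $U$ is self-dual.

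The subquotient $\mathcal F^{-+}$ becomes $W_{\alpha/\beta}$. The explicit reciprocity law \cite[Theorem 10.2.2]{KLZ} applies the Coleman map to this component of $\kappa$, and then the two functionals of \cite[Proposition 10.1.1]{KLZ}. The result is a unit times $(c^2-c^{2s})\,\cD(g_\alpha,g^*,s)$. The factor $c^2-c^{2s}$ is a unit on our branch. The Coleman map of a residually non-trivial unramified character is an isomorphism onto a free $\Lambda$-module of rank one. The two functionals come from Ohta's isomorphisms: one is an isomorphism onto the Hecke algebra and the other maps onto $I_\ba$. This gives the first formula in (2). The class is symmetric in the two families up to sign, and exchanging them gives the second.
\end{proof}

\section{The Kolyvagin argument}\label{SectionKol}

This section is devoted to the proof of the following result.

\begin{theorem}\label{kol}
The class $\kappa$ belongs to $\Lambda z$.
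\end{theorem}

Every element of $G_\Q$ fixes a plane in $U$, so the Euler factors at Kolyvagin primes have a double zero and the theory of \cite{MR} does not apply. We work instead with the matrix $\Phi$ of $C_Q$. We choose $Q$ so that the linear part of $\Phi$ has coprime maximal minors, and deduce that $\kappa_Q$ is a multiple of the vector of minors to sufficiently high order.

Let $S\subset H^1(\Q,\bar W(1))$ be the space of classes that are unramified outside $p$ and are killed at $p$ by $e$. Let $S^*\subset H^1(\Q,\bar W)$ be the dual Selmer group. The local condition at $p$ has dimension two, and so has the subspace of $\bar W(1)$ fixed by complex conjugation. By the Greenberg--Wiles formula, $S$ and $S^*$ have the same dimension $d$.

If $d=0$, then $H^1(C(\F))$ embeds in the line spanned by $p$ in $H^1(\Q,\F(1))$. Thus $H^2(C(\F))=0$, the element $z$ generates $H^1(C(\Lambda))$, and there is nothing to prove. We assume from now on that $d\geq1$. Put
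\[
r=d+2,\qquad K=2r+2,
\]
and fix integers $m\geq1$ and $n\geq m+K$.

\subsection{Choice of the auxiliary primes}

Fix $\tau\in\Delta$ with $\tau\neq1$; it fixes exactly a line of $\bar W$. Call a prime $q\nmid6cNp$ \emph{admissible} if $\Fr_q=\tau$ in $\Delta$, for a suitable place above $q$, and $q\equiv1+p^n\pmod{p^{n+1}}$. For such a prime let $\sigma$ be a generator of tame inertia, and let $\varphi$ be a Frobenius element fixing $\Q_q(\mu_q)$. A local class with values in $\bar W$ or $\bar W(1)$ is a homomorphism to the line $\bar W^\tau\simeq\F$, and is determined by its values at $\sigma$ and $\varphi$. The local Tate pairing of $w$ and $w^*$ is a non-zero multiple of
\begin{equation}\label{pairing}
w(\sigma)\,w^*(\varphi)-w(\varphi)\,w^*(\sigma).
\end{equation}

Let $\F_0$ be the field generated by the traces of $\bar W$, and let $W_0$ be a model of $\bar W$ over $\F_0$. All the Selmer conditions on $\bar W$ and $\bar W(1)$ used below are defined over $\F_0$, and all global classes will be chosen rational over $\F_0$.

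\begin{lemma}\label{cheb}
Suppose we are given finitely many linearly independent classes in each of $H^1(\Q,W_0(1))$ and $H^1(\Q,W_0)$, and distinct admissible primes $q_1,\dots,q_{i-1}$. Then there are infinitely many admissible primes $q$ for which each of the following holds or fails, as we please:
\begin{enumerate}
\item a given class of the list is locally trivial at $q$;
\item a given one of $p,q_1,\dots,q_{i-1}$ is a $p$th power modulo $q$;
\item $q$ is a $p$th power modulo a given $q_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Conditions (2) and (3) concern the value at $\Fr_q$ of independent classes with coefficients in $\mu_p$ and $\F_p$. Let $L=H(\mu_{p^{n+1}})$, whose Galois group is $\Delta\times(\Z/p^{n+1})^\times$. The modules $W_0(1),W_0,\mu_p,\F_p$ are simple and pairwise non-isomorphic over $\F_p[\Gal(L/\Q)]$, with endomorphism fields $\F_0,\F_0,\F_p,\F_p$. The first three have trivial $H^1(L/\Q,\cdot\,)$, and $L$ is unramified at the $q_j$. So all our classes remain independent on $G_L$, and their joint evaluation maps $G_L$ onto the product of their coefficient modules. Multiply a lift of $(\tau,1+p^n)$ by a suitable element of $G_L$ and apply Chebotarev's theorem.
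\end{proof}

We choose admissible primes $q_1,\dots,q_r$ one after another, with elements $\sigma_i,\varphi_i$ as above, and put $Q=\{q_1,\dots,q_r\}$. Writing $q_{r+1}=p$, we require at each step that
\begin{equation}\label{link}
q_j\text{ is a $p$th power modulo }q_i\iff j\neq i+1\qquad(i\le r,\ j\le r+1,\ j\neq i).
\end{equation}
The other requirements are as follows.

\emph{The first $d$ primes.} Let $b_1,\dots,b_d$ and $b_1^*,\dots,b_d^*$ be bases of $S$ and $S^*$. For $i\le d$ choose $q_i$ so that $b_j(\varphi_i)$ and $b_j^*(\varphi_i)$ are non-zero exactly when $j=i$. Then $S$ and $S^*$ inject into the local cohomology at $Q_0=\{q_1,\dots,q_d\}$. By Poitou--Tate duality, once we allow ramification at $Q_0$, global classes can be prescribed at the other places modulo the local conditions. In particular there is $w_0\in H^1(\Q,\bar W(1))$, unramified outside $Q_0\cup\{p\}$, whose image under $e$ at $p$ is a non-zero multiple of the Kummer class of $p$. Subtracting an element of $S$, we arrange that $w_0(\varphi_i)=0$ for $i\le d$.

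\emph{The prime $q_{d+1}$.} Choose it so that $w_0$ and all the $b_j$ are locally trivial there, and no $b_j^*$ is. There is a class $w_1$ that satisfies the conditions of $S$ outside $Q_0\cup\{q_{d+1}\}$, with $w_1(\sigma_{d+1})=1$ and $w_1(\varphi_i)=0$ for $i\le d$. Pairing it with $b_i^*$ and using \eqref{pairing} and global reciprocity, we find
\[
w_1(\sigma_i)\neq0\qquad(i\le d).
\]
Likewise there is a class $w^*$ that satisfies the conditions of $S^*$ outside $Q_0\cup\{q_{d+1}\}$, with $w^*(\sigma_{d+1})=1$.

\emph{The prime $q_{d+2}$.} Choose it so that all the $b_j$ and $b_j^*$ are locally trivial there, while $w_0$, $w_1$ and $w^*$ are not. There is a class $w_2$ that satisfies the conditions of $S$ outside $Q_0\cup\{q_{d+2}\}$, with $w_2(\sigma_{d+2})=1$ and $w_2(\varphi_i)=0$ for $i\le d$. Pairing it with the $b_i^*$ shows that it is locally trivial at $Q_0$. Pairing it with $w^*$ then shows that
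\[
w_2(\varphi_{d+1})\neq0 .
\]

\begin{lemma}\label{basis}
Let $\hat w_0$ be the sum of $w_0$ and the multiple of the scalar class of $p$ for which $e(\hat w_0)$ is trivial at $p$. Then $H^1(C_Q(\F))$ has the basis
\[
q_1,\dots,q_r,\quad b_1,\dots,b_d,\quad w_1,\ w_2,\ \hat w_0,
\]
where the $q_i$ are viewed as Kummer classes with values in the scalars.
\end{lemma}
\begin{proof}
The scalar component of a class is a combination of $p$ and the $q_i$, and the $q_i$ are $p$th powers in $\Q_p$. After subtracting multiples of the $q_i$, $\hat w_0$, $w_1$ and $w_2$, we are left with a class that satisfies the conditions of $S$ outside $Q_0$. Pairing it with the $b_i^*$ shows that it lies in $S$. Linear independence is clear.
\end{proof}

\subsection{Study of the matrix $\Phi$}

Let
\[
B=\Lambda/p^m,\qquad\omega=\gamma^{p^{n-1}}-1,\qquad\tilde A=B[[x_1,\dots,x_r]],\qquad A=\tilde A/(x_1,\dots,x_r)^K .
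\]
Since $n\geq m+K$, we have $\sum_{j<p^n}(1+x_i)^j=0$ in $A$. In particular there is a homomorphism $\Lambda[\Delta_Q]\to A$ with $\chi(\sigma_i)\mapsto1+x_i$. By Lemma \ref{basis}, $C_Q(A)$ is represented by a minimal complex $\Phi:A^{2r+1}\to A^{2r}$, and we take a basis of the source that lifts the basis of that lemma.

Only the summand $U^\tau=\cO\oplus W^\tau$ contributes to the local cohomology at $q_i$. The relation $\varphi\sigma\varphi^{-1}=\sigma^{q_i}$ and the identity above show that this cohomology is computed by two copies of the complex $A\to A^2\to A$ with last differential
\[
\big(w(\sigma_i),w(\varphi_i)\big)\longmapsto(\chi(\varphi_i)-1)\,w(\sigma_i)-x_i\,w(\varphi_i).
\]
The map $H^2(C_Q(\F))\to\bigoplus_iH^2(\Q_{q_i},\bar U(1))$ is onto because $H^3(C(\F))=0$, and both sides have dimension $2r$. So a chain map representing localization at $Q$ is an isomorphism in degree two. Using it to identify the targets, we see that $\Phi$ has two rows for each $i$, a scalar row and a $W$-row. Each has the form
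\begin{equation}\label{rows}
(\chi(\varphi_i)-1)\,\mathbf s-x_i\,\mathbf f,
\end{equation}
where the row vectors $\mathbf s$ and $\mathbf f$ reduce modulo the maximal ideal to the values of our basis at $\sigma_i$ and $\varphi_i$.

Here $\chi(\varphi_i)=(1+\omega)^{u_i}\prod_{j\neq i}(1+x_j)^{l_{ij}}$ with $u_i\in\Z_p^\times$. By \eqref{link}, the integer $l_{ij}$ is prime to $p$ exactly when $j=i-1$. Lifting $\mathbf s$ and $\mathbf f$ arbitrarily, formula \eqref{rows} defines a matrix $\tilde\Phi$ over $\tilde A$ with entries in $J=(\omega,x_1,\dots,x_r)$. This ideal is generated by a regular sequence, so
\[
\mathrm{gr}_J\tilde A=(B/\omega)[y,x_1,\dots,x_r],
\]
where $y$ is the class of $\omega$. Let $\Phi_1$ be the matrix of linear forms given by $\tilde\Phi$ modulo $J^2$, and let $\bar\Phi_1$ be its reduction to $\F[y,x_1,\dots,x_r]$.

\begin{proposition}\label{coprime}
The maximal minors of $\bar\Phi_1$ have no common factor.
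\end{proposition}
\begin{proof}
A star denotes a non-zero element of $\F$, not necessarily the same at each occurrence. The linear parts of the elements $\chi(\varphi_i)-1$ are
\[
P_1=*y,\qquad P_i=*y+*x_{i-1}\quad(2\le i\le r).
\]
The Kummer class of $q_i$ vanishes at $\varphi_i$, since $\Q_{q_i}(\mu_{q_i})$ contains a $p$th root of $q_i$. So by \eqref{link} the $i$th scalar row has just two non-zero entries. One is $*P_i$, in the column of $q_i$. The other is $*x_i$, in the column of $q_{i+1}$ if $i<r$ and in the column of $\hat w_0$ if $i=r$.

The $W$-rows vanish in the columns of the $q_j$. With $x=x_{d+1}$ and $x'=x_{d+2}$, their other entries are
\[
\begin{array}{c|cccc}
 & b_j & w_1 & w_2 & \hat w_0\\ \hline
i\le d & *\,\delta_{ij}x_i & *P_i & 0 & \epsilon_iP_i\\
d+1 & 0 & P_{d+1}-\epsilon x & *x & 0\\
d+2 & 0 & *x' & P_{d+2}-\epsilon'x' & *x'
\end{array}
\]
for some $\epsilon_i,\epsilon,\epsilon'\in\F$ over which we have no control. Let
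\[
R=(P_{d+1}-\epsilon x)(P_{d+2}-\epsilon'x')+*xx'
\]
be the minor formed by the last two rows and the columns $w_1,w_2$. It contains the monomial $y^2$.

We claim that $R$ is irreducible. It has degree one in $x'$, with coefficients
\[
R_0=(P_{d+1}-\epsilon x)P_{d+2},\qquad R_1=*x-\epsilon'(P_{d+1}-\epsilon x).
\]
The form $R_1$ is non-zero and is not a multiple of $P_{d+1}-\epsilon x$, because the latter is independent of $x$. It is not a multiple of $P_{d+2}=*y+*x$ either: it involves $x_d$ if $\epsilon'\ne0$, and it does not involve $y$ if $\epsilon'=0$. So $R_0$ and $R_1$ are coprime, as claimed.

Put $P=P_1\cdots P_r$ and $X=x_1\cdots x_d$. Up to non-zero constants, some of the maximal minors are as follows.
\[
\begin{array}{c|c}
\text{column omitted} & \text{minor}\\ \hline
w_1 & P\,X\,xx'\\
q_1 & X^2\,xx'\,R\\
\hat w_0 & P\,X\,R\\
b_i & P\,(X/x_i)\,P_i\,(*\epsilon_iR+*xx')
\end{array}
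\]
By the first line, a common irreducible factor is one of the $P_j$ or one of the $x_j$. The second line excludes the $P_j$, and the third excludes $x$ and $x'$. The last excludes $x_i$ for $i\le d$, since its final factor either contains $y^2$ or equals $*xx'$.
\end{proof}

\begin{remark}
The second minor is where the coupling enters: it is non-zero because $\hat w_0$ has a scalar component. If the two summands did not interact and the scalar rows involved only the columns of the $q_j$, then $P$ would divide every minor. It is the leading term of the unwanted Kubota--Leopoldt factor.
\end{remark}

\subsection{Proof of Theorem \ref{kol}}

Let $\tilde z$ be the vector of signed maximal minors of $\tilde\Phi$. By Proposition \ref{coprime}, the kernel of $\bar\Phi_1$ is generated by its vector of minors. The same then holds for $\Phi_1$. Indeed, this asserts exactness in the middle of a three-term complex of free modules over the artinian local ring $B/\omega$, and it follows by d\'evissage from exactness over the residue field.

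Let $v\in\tilde A^{2r+1}$ lift the image of $\kappa_Q$ in $H^1(C_Q(A))=\ker\Phi$. Then $\tilde\Phi v\equiv0\pmod{J^K}$. Suppose that $v\equiv0\pmod{J^a}$ with $0\le a\le K-2$. The class of $v$ in degree $a$ is killed by $\Phi_1$, so after subtracting a multiple of $\tilde z$ we have $v\equiv0\pmod{J^{a+1}}$. This does not change $\tilde\Phi v$. By induction, the original vector satisfies
\[
v\in\tilde A\,\tilde z+J^{2r+1}\tilde A^{2r+1}.
\]

Now set all the $x_i$ equal to zero. By Theorem \ref{BF}(1), $v$ becomes a unit times $\omega^{2r}\kappa$. To see what becomes of $\tilde z$, note that the cone of $C(B)\to C_Q(B)$ is the sum over $q\in Q$ of the complexes
\[
U\otimes B\xrightarrow{\ \chi(\Fr_q)\Fr_q-1\ }U\otimes B
\]
in degrees $1$ and $2$. Each has determinant a unit times $\omega^2$, which is not a zero divisor in $B$. Hence $H^1(C_Q(B))=H^1(C(B))$. Representing $C_Q(B)$ by a block triangular matrix, we also see that $\tilde z$ becomes a unit times $\omega^{2r}z$.

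Cancelling $\omega^{2r}$, we get $\kappa=bz+\omega v'$ with $b\in B$ and $v'\in B^{2r+1}$. The vector $v'$ is a cocycle because $\omega v'$ is one. Therefore, if $\Lambda^{s+1}\to\Lambda^s$ represents $C(\Lambda)$,
\[
\kappa\in\Lambda z+(p^m,\gamma^{p^{n-1}}-1)\,\Lambda^{s+1}.
\]
This holds for arbitrarily large $m$ and $n$, and $\Lambda z$ is closed in $\Lambda^{s+1}$. \qed

\section{Proof of the main theorems}

By Theorem \ref{kol} we may write $\kappa=\mu z$ with $\mu\in\Lambda$. Apply $\loc_\alpha$ and $\loc_\beta$. Theorem \ref{BF}(2) and Proposition \ref{FE} give
\begin{equation}\label{both}
\cE_N\,c_\xi\,\cG_\xi\sim\mu f_\xi\qquad\text{for both }\xi=\alpha\text{ and }\xi=\beta .
\end{equation}
The point is that $\mu$ does not depend on $\xi$.

\begin{proposition}\label{unit}
We have $\mu\sim\cE_N$.
\end{proposition}
\begin{proof}
By Proposition \ref{nonzero} we can choose $\xi$ so that $f_\xi$ vanishes at no finite order character of $\Gamma$, the trivial one included. Then $f_\xi$ is coprime to $\cE_N$. Since $c_\xi\cG_\xi\in\Lambda$, equation \eqref{both} shows that $\mu=\cE_N\mu_0$ with $\mu_0\in\Lambda$.

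Cancel $\cE_N$ and evaluate at the trivial character. By Propositions \ref{value} and \ref{easy},
\[
c_\xi\,a'_\xi\sim\mu_0[0]\,f_\xi[0]\in\mu_0[0]\,\delta_\xi\,a'_\xi\,\cO .
\]
Proposition \ref{easy} also shows that $a'_\xi\neq0$, because $f_\xi[0]\ne0$. Hence $\mu_0[0]\,\delta_\xi$ divides $c_\xi$. But $c_\xi$ divides $\delta_\xi$ by Lemma \ref{cong}. So $\mu_0[0]$ is a unit, and therefore so is $\mu_0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{main2}]
Propositions \ref{nonzero} and \ref{char} show that $\cU$ is free of rank one and that $\cX_\alpha$ is torsion, with characteristic ideal $(tf_\alpha)$. By \eqref{both} and Proposition \ref{unit} we have $f_\alpha\sim c_\alpha\cG_\alpha$. So $tf_\alpha\sim\theta_\alpha$ by \eqref{theta}, which is Theorem \ref{main}.

The element $\kappa_W$ is the image of $\kappa$ in $\cU$. By Proposition \ref{unit}, $\cE_N^{-1}\kappa_W$ is a unit multiple of the image of $z$, and Theorem \ref{main2} follows from Proposition \ref{char}.
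\end{proof}

\end{document}
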